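\documentclass[a4paper,USenglish,numberwithinsect]{lipics-v2021}
\hideLIPIcs
\nolinenumbers
\usepackage{mathtools,amssymb}
\newcommand{\parhead}[1]{\par\medskip\noindent\textbf{#1}\nobreak\hspace{0.5em}\ignorespaces}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\vc}[1]{\boldsymbol{#1}}
\newcommand{\va}{\vc a}\newcommand{\vb}{\vc b}\newcommand{\ve}{\vc e}
\newcommand{\vg}{\vc g}\newcommand{\vh}{\vc h}\newcommand{\vp}{\vc p}
\newcommand{\vq}{\vc q}\newcommand{\vt}{\vc t}\newcommand{\vu}{\vc u}
\newcommand{\vv}{\vc v}\newcommand{\vw}{\vc w}\newcommand{\vx}{\vc x}
\newcommand{\vy}{\vc y}\newcommand{\vz}{\vc z}
\newcommand{\wo}{\vc w^\circ}
\newcommand{\cF}{\mathcal F}\newcommand{\cW}{\mathcal W}\newcommand{\cA}{\mathcal A}
\newcommand{\Span}{\operatorname{span}}\newcommand{\pos}{\operatorname{pos}}
\title{Stratifiability is decidable in dimension four and encodes elliptic curves in dimension five}
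\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\titlerunning{Stratifiability in fixed dimension}
\authorrunning{Claude}
\Copyright{Claude}
\begin{document}\maketitle

\begin{abstract}
Stratifiable semilinear sets are the exponent sets of letter-bounded context-free languages. Cadilhac recently reduced the existence of a rational zero of a polynomial to stratifiability, and asked in which dimensions stratifiability is decidable, the first open case being three. We prove that it is decidable in every dimension up to four. In dimension five, a decision procedure would determine whether an elliptic curve with full rational $2$-torsion has positive rank. It would thus decide the congruent number problem, for which no algorithm is known. We also strengthen Cadilhac's reduction: a polynomial in $n$ variables that is computed with $m$ multiplications needs only dimension $n+3m+4$, where the earlier bound is quadratic. All three results are unconditional. They go through one intermediate problem, that of covering a polyhedral set by finitely many cones with stratified rational generators.
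\end{abstract}

\section{Introduction}
A set $S\subseteq\N^d$ determines a \emph{letter-bounded} language over $d$ distinct letters,
\[
 L(S)=\{a_1^{n_1}\cdots a_d^{n_d}:\vc n\in S\}.
\]
We call $d$ the \emph{dimension}. When $S$ is semilinear, we would like an algorithm that tells whether $L(S)$ is context-free. How many letters can such an algorithm handle?

Ginsburg and Spanier \cite{GS66} showed that $L(S)$ is context-free exactly when $S$ is \emph{stratifiable}. This means that $S$ is a finite union of linear sets in which each period has at most two nonzero coordinates and no two periods of one linear set cross. All semilinear subsets of $\N^2$ are stratifiable. In $\N^3$ the diagonal $\{(n,n,n):n\in\N\}$ is not, although its complement is.

The decision problem was posed in 1966. Cadilhac \cite[Theorem~1.1]{Cad} recently gave a many-one reduction to it from the existence of a rational zero of a polynomial. His conclusion asks for which fixed dimensions the problem is decidable, and in particular whether it is decidable in dimension three.

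We prove the following. In its third item, additions and multiplications by rational constants are not counted.

\begin{theorem}[Main result]\label{thm:main}
\leavevmode
\begin{enumerate}
\item Stratifiability of semilinear subsets of $\N^d$ is decidable for $d\le4$.
\item From integers $0<a<b$ one can compute a semilinear set $S\subseteq\N^5$ that is stratifiable if and only if the curve $y^2=x(x+a)(x+b)$ has infinitely many rational points.
\item From a straight-line program with $m\ge1$ multiplications for a polynomial $f\in\Q[x_1,\ldots,x_n]$ one can compute a semilinear set $S\subseteq\N^{n+3m+4}$ that is stratifiable if and only if $f$ has a rational zero.
\end{enumerate}
\end{theorem}

The third item contains the main theorem of \cite{Cad}. On the same input, with one new unknown for each multiplication, the construction there has dimension greater than $8(n+m)^2$.

Section~\ref{sec:overview} outlines the arguments, and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:cones} replaces stratifiability by a covering problem. Section~\ref{sec:upper} solves that problem in dimension four, and Section~\ref{sec:lower} encodes equations in it from dimension five on. Section~\ref{sec:main-proof} assembles the theorem. Proofs omitted from these sections are in the appendices.

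\parhead{Consequences for decidability.}
The curves in the second item are, up to isomorphism, all elliptic curves over $\Q$ with full rational $2$-torsion. For $(a,b)=(n,2n)$, the condition says that $n$ is a congruent number, that is, the area of a right triangle with rational sides. To our knowledge no algorithm is known even for this case; see \cite{DDM}. So the first item cannot be extended by a single dimension without settling an open problem of number theory.

Undecidability of rational solvability was announced by OpenAI \cite{H10}, and recent preprints give Diophantine definitions of $\Z$ in $\Q$ \cite{BB,Sun}. Combined with either \cite{Cad} or our third item, such a definition makes stratifiability undecidable in some fixed dimension (Corollary~\ref{cor:undecidable}). Theorem~\ref{thm:main} does not rely on those preprints. We do not determine the least dimension in which the problem is undecidable.

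\parhead{Related work.}
Ginsburg and Spanier \cite[Theorem~2.2]{GS66} solve the problem for one linear set, and Ibarra and Seki \cite{IS} give further decidable cases. Leroux, Penelle, and Sutre \cite{LPS} show that it is coNP-complete for the solution set of one system of linear inequalities. They too pass from a polyhedron to a cone, and Theorem~\ref{thm:cones} extends that step to all semilinear sets. From Cadilhac \cite{Cad} we take the plan of the lower bound: one designated point can be covered only by means of a rational solution, and the other points are covered separately. Our construction is different, using small obstacles in place of linear subspaces. Contacts that force algebraic conditions on an inscribed polytope are familiar from the nested polytope problem \cite{CKMSW,DHM}.

\section{Overview of the arguments}\label{sec:overview}
\parhead{The intermediate covering problem.}
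A \emph{stratified cone} consists of the combinations, with strictly positive coefficients, of a stratified set of rational vectors. Given a Boolean combination $C$ of homogeneous rational linear inequalities, we ask whether $C$ is a finite union of stratified cones. Constants and congruences can be removed from any instance of stratifiability, leaving finitely many questions of this form.

Viewed projectively, the nonnegative orthant is a simplex, and the generators of a stratified cone are rational points on its edges. In dimension three we must therefore cover a polygonal subset of a triangle by open polygons, chords, and points whose vertices lie on the boundary. The diagonal is the center of the triangle. It has no cover, since no vertex can be placed there.

\subsection{Upper bound: from covers to rational points}
By compactness, a cover exists as soon as each infinitesimal piece of $C$ lies in one stratified cone contained in $C$. Such a cone can be taken to have at most $d$ generators, each sliding along an edge. The admissible positions form a semialgebraic set, and we need the closure of its rational points.

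For $d=4$, this set is described by determinants that vanish when the cone touches the complement of $C$. Almost all the varieties they define have rational parametrizations. The one exception is a type of curve on which an edge and two faces of a tetrahedron are in contact. We never need the rational points of such a curve, because one of the two faces can always be withdrawn from its contact.

\subsection{Lower bound: from equations to covers}
Fix a positive point $\vp$. We delete from the orthant a small convex set with apex $\vp$, keeping $\vp$ itself. The stratified cones through $\vp$ that remain form one family $\sigma(\vw)$, indexed by the hyperplanes $\vw^\perp$ containing them. Deleting two short segments confines $\vw$ to a small neighborhood.

Next, requiring a facet of $\sigma(\vw)$ to pass on a given side of a short segment is a quadratic inequality in $\vw$. Two segments from one ruling of a quadric surface give opposite inequalities, and hence an equation. In dimension five, $\vw$ ranges over a projective $3$-space and two facets are available. Two quadrics there meet in a curve of genus one.

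Finally, the deleted sets are small and in general position. The points other than $\vp$ can then be covered by simple sets, such as slabs between parallel hyperplanes, whose languages are context-free.

\section{Preliminaries}\label{sec:prelim}
Vectors are bold, $\ve_1,\ldots,\ve_d$ is the standard basis, and a vector $\vw$ is identified with the form $\vx\mapsto\vw\cdot\vx$. The \emph{support} of a vector is the set of its nonzero positions. For $B\subseteq\{1,\ldots,d\}$, the vector $\vx_B$ agrees with $\vx$ on $B$ and is zero on the complement $\bar B$. We write $\vx>0$ if all coordinates are positive.

For finite $P\subseteq\N^d$, let $P^*$ be the monoid it generates. Sets $\vb+P^*$ with $\vb\in\N^d$ are \emph{linear}, and their finite unions are \emph{semilinear}. Semilinear sets are effectively the Presburger-definable ones \cite[Theorem~1.3]{GS66}. A finite set of nonzero nonnegative vectors is \emph{stratified} if all its supports have size at most two and no two of them are $\{i,k\}$ and $\{j,l\}$ with $i<j<k<l$. A set is \emph{stratifiable} if it is a finite union of linear sets $\vb+P^*$ with $P$ stratified.

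\begin{theorem}[{\cite[Theorem~2.1]{GS66}}]\label{thm:GS}
A set $S\subseteq\N^d$ is stratifiable exactly when $L(S)$ is context-free.
\end{theorem}

A \emph{conic set} is a subset of $\R_{\ge0}^d$ defined by a Boolean combination of inequalities $\va\cdot\vx\ge0$ with $\va\in\Z^d$. Every nonempty conic set has a rational point, so inclusions between conic sets can be checked on rational points. Put
\[
 \pos P=\Bigl\{\sum_{\vp\in P}\lambda_{\vp}\vp:\text{all }\lambda_{\vp}>0\Bigr\},
 \qquad \pos\emptyset=\{\vc0\}.
\]
If $P$ is rational and stratified, the conic set $\pos P$ is a \emph{stratified cone}. Triangulating it shows that it is a finite union of stratified cones with linearly independent generators. A \emph{cover} of $C$ is a finite family of stratified cones whose union is exactly $C$.

Semialgebraic sets have real algebraic coefficients. We use the decidability of the first-order theory of the reals, and the effective decomposition of a semialgebraic set into connected analytic cells \cite{BPR}. We also use the effective decomposition of algebraic sets into irreducible components.

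\section{From semilinear sets to cone covers}\label{sec:cones}
Define $S$ within $\Z^d$ by a Boolean combination of inequalities $\va\cdot\vx\ge b$ and congruences modulo a fixed $M$. For $\vc c\in\Z^d$, obtain a set $C_{\vc c}$ of real vectors $\vv$ as follows. Replace every congruence by its truth value at $\vc c$, and every inequality by
\[
 \va\cdot\vv>0\quad\text{or}\quad(\va\cdot\vv=0\text{ and }\va\cdot\vc c\ge b).
\]
A rational $\vv$ belongs to $C_{\vc c}$ exactly when $\vc c+n!\,\vv\in S$ for all large $n$. In particular $C_{\vc c}$ is conic. It depends only on the truth values of the atoms at $\vc c$, so these sets form a finite, computable list.

\begin{theorem}[Removing constants and congruences]\label{thm:cones}
A semilinear set $S$ is stratifiable if and only if every $C_{\vc c}$ has a cover. For a conic set $C$, the set $C\cap\N^d$ is stratifiable if and only if $C$ has a cover.
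\end{theorem}

The proof is in Appendix~\ref{app:cones}.

\section{From cone covers to rational points}\label{sec:upper}
A \emph{frame} is a sequence $V_1,\ldots,V_k$ of nonzero rational subspaces of $\R^d$ whose sum is direct; we allow $k=0$. A \emph{flag} of the frame is a tuple $(\vv_1,\ldots,\vv_k)\in\prod_iV_i$. It is \emph{generic} if no $\vv_i$ belongs to a proper rational subspace of $V_i$. It \emph{lies in} a conic set if that set contains $\vv_1+\epsilon\vv_2+\cdots+\epsilon^{k-1}\vv_k$ for all small $\epsilon>0$.

\begin{lemma}[Compactness]\label{lem:compact}
A conic set $C$ has a cover if and only if every generic flag lying in $C$ lies in a stratified cone contained in $C$.
\end{lemma}

A \emph{shape} is a list $\vp_1,\ldots,\vp_r$ with $r\le d$ whose supports satisfy the conditions for a stratified set. Each member is either \emph{fixed}, and equal to some $\ve_i$, or \emph{moving}, and of the form $\vp_a=\ve_i+t_a\ve_{i'}$ with $i<i'$ and its own parameter $t_a$. Let $n$ be the number of moving vectors.

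Given $C$, a frame, a shape, and a map $\iota\colon\{1,\ldots,r\}\to\{1,\ldots,k\}$, the \emph{parameter set} $W\subseteq\R_{>0}^n$ consists of the $\vt$ such that the $\vp_a$ are linearly independent and
\begin{equation}\label{eq:W}
 \pos\{\vp_1,\ldots,\vp_r\}\subseteq C,\qquad
 V_i\subseteq\Span\{\vp_a:\iota(a)\le i\}\quad(1\le i\le k).
\end{equation}
The next lemma holds in every dimension. The proposition after it is where we need $d=4$.

\begin{lemma}\label{lem:algorithm}
Fix $d$. Suppose that the closure of $W\cap\Q^n$ is semialgebraic and can be computed, for all parameter sets $W$ in dimension $d$. Then the existence of a cover is decidable in dimension $d$.
\end{lemma}

\begin{proposition}\label{prop:closure}
For $d=4$, the closure of $W\cap\Q^n$ is semialgebraic and can be computed.
\end{proposition}

These three statements are proved in Appendix~\ref{app:upper}.

\section{From equations to cone covers}\label{sec:lower}
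Fix $d\ge5$, an index $3\le j\le d-2$, and a rational vector $\vp>0$. Put $I=\{1,\ldots,j-1\}$ and $J=\{j+1,\ldots,d\}$. Let $\cW$ be the set of $\vw\in\R^d$ with
\[
 w_1,w_d>0,\qquad w_2,\ldots,w_{d-1}<0,\qquad
 \vw\cdot\vp=0,\qquad \vw\cdot\vp_I>0,\qquad \vw\cdot\vp_J>0.
\]
A \emph{split form} is a quadratic form
\begin{equation}\label{eq:split}
 Q(\vw)=(\vw\cdot\va)(\vw\cdot\vb)+(\vw\cdot\va')(\vw\cdot\vb'),
\end{equation}
where, for some $B\in\{I,J\}$, the rational vectors $\va,\va'$ are supported in $B$ and the rational vectors $\vb,\vb'$ in $\bar B$.

A \emph{pointed system} consists of these data, finitely many split forms $Q_k$, a nonzero rational vector $\vh$ supported in $I$, and a point $\wo\in\cW$ with algebraic coordinates. We require that $\wo\cdot\vh\ge0$, that every $Q_k$ vanish at $\wo$, and that every gradient $\vz=\nabla Q_k(\wo)$ satisfy
\begin{equation}\label{eq:gradient}
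 \vz>0,\qquad z_1/z_2\ne p_1/p_2,\qquad z_{d-1}/z_d\ne p_{d-1}/p_d.
\end{equation}
A \emph{solution} is a common zero $\vw\in\cW$ of the $Q_k$ with $\vw\cdot\vh>0$.

\begin{theorem}[Local reduction]\label{thm:local}
From a pointed system in dimension $d$ and a rational $\delta>0$ one can compute a conic set $C\subseteq\R^d$ with the following properties.
\begin{enumerate}
\item If $C$ has a cover, there is a rational solution within distance $\delta$ of $\wo$.
\item If $\wo$ is a limit of rational solutions, then $C$ has a cover.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:lower}. To apply the theorem we must find coordinates in which \eqref{eq:gradient} holds. We use the following elementary fact: if finitely many real linear forms are positive at a common point, then they all have positive coefficients in some rational basis of the space of forms. Indeed, they lie in the interior of a sufficiently wide rational simplicial cone.

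\subsection{Elliptic curves in dimension five}
\begin{lemma}\label{lem:elliptic}
From integers $0<a<b$ one can compute a conic set in $\R^5$ that has a cover if and only if $E\colon y^2=x(x+a)(x+b)$ has infinitely many rational points.
\end{lemma}
\begin{proof}
In unknowns $c_0,\ldots,c_4$, consider the linear form $c_2-c_0+c_3$ and the quadratic forms
\[
 Q_1=c_1c_4-c_2\bigl(c_0-(a+1)c_3\bigr),\qquad
 Q_2=c_1c_3-c_4\bigl(c_2+(b-a)(c_0-c_2)\bigr).
\]
Put $c_3=1$, $c_2=x+a$, and $c_1=y$. The three forms vanish exactly when $c_0=x+a+1$, $yc_4=x(x+a)$, and $y=c_4(x+b)$. For $x>0$, their common zeros thus correspond to the points of $E$, and rational zeros to rational points. Let $\vc c^\circ$ correspond to the real point with $x=\frac12$ and $y>0$. All its coordinates are positive.

We take $j=3$ and $w_3=-c_0$. The coordinates $w_1,w_2$ will be a basis of the forms in $c_1,c_2$, and $w_4,w_5$ a basis of the forms in $c_3,c_4$. Then $Q_1$ is split with $B=I$, and $Q_2$ with $B=J$. Define $\vp$ by $\vw\cdot\vp=c_2-c_0+c_3$. This form and the differentials of $Q_1,Q_2$ at $\vc c^\circ$ decompose as follows.
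\[
\begin{array}{c|c|c|c}
 &\text{part in }c_1,c_2&\text{coefficient of }w_3&\text{part in }c_3,c_4\\\hline
 \vp&c_2&1&c_3\\
 \nabla Q_1&c_4^\circ c_1-\frac12c_2&c_2^\circ&(a+1)c_2^\circ c_3+c_1^\circ c_4\\
 \nabla Q_2&c_1-(1-b+a)c_4^\circ c_2&(b-a)c_4^\circ&c_1^\circ c_3-(b+\frac12)c_4
\end{array}
\]
At $\vc c^\circ$, the three left parts take the values $c_2^\circ$, $0$, and $(b-a)c_4^\circ c_0^\circ$. The part with value $0$ is a nonzero form, so all three are positive at some nearby point. Choose $w_1,w_2$ so that they have positive coefficients. One of them vanishes at $\vc c^\circ$, so $w_1^\circ$ and $w_2^\circ$ have opposite signs. Order the basis so that $w_1^\circ>0$.

The right parts take the values $1$, $c_2^\circ c_0^\circ$, and $0$. In the same way we obtain positive coefficients and $w_5^\circ>0>w_4^\circ$. Hence $\vp>0$ and $\wo\in\cW$. Both gradients involve $c_1$ and $c_4$, whereas $\vp$ involves neither, which completes \eqref{eq:gradient}. Take $\vh=\vp_I$.

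Apply Theorem~\ref{thm:local} with $\delta$ so small that solutions within distance $\delta$, rescaled to $c_3=1$, have $0<x<1$. A cover yields a rational point with $0<x<1$. By the Nagell--Lutz theorem, affine rational torsion points have integer coordinates \cite{ST}, so this point has infinite order. Conversely, an infinite subgroup of $E(\R)\cong\R/\Z\times\Z/2\Z$ is dense in the identity component, whose affine points are those with $x\ge0$. So if $E(\Q)$ is infinite, $\wo$ is a limit of rational solutions.
\end{proof}

\subsection{Arbitrary polynomials in linear dimension}
A \emph{straight-line program with $m$ multiplications} defines $x_{n+k}=\ell_k\ell_k'$ for $1\le k\le m$, where $\ell_k,\ell_k'$ are rational affine forms in $x_1,\ldots,x_{n+k-1}$. Its output $f$ is a rational affine form $\ell$ in $x_1,\ldots,x_{n+m}$.

\begin{lemma}\label{lem:polynomial}
From such a program with $m\ge1$ one can compute a conic set in $\R^{n+3m+4}$ that has a cover if and only if $f$ has a rational zero.
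\end{lemma}
\begin{proof}
We may assume that no $\ell_k$ is zero, by writing a zero product as $1\cdot0$. Homogenize all the affine forms with a new variable $x_0$, and put $\ell_0=x_0$. After changing the signs of some pairs $(\ell_k,\ell_k')$, the forms $\ell_0,\ldots,\ell_m$ are positive at a common point.

Use $n+2m+2$ \emph{left} unknowns $\xi,x_0,\ldots,x_{n+m},u_1,\ldots,u_m$ and $m+2$ \emph{right} unknowns $\eta,y_0,\ldots,y_m$. Impose the equations
\begin{align*}
 \ell_k\eta&=\xi y_k&&(0\le k\le m),\\
 (\ell_k+u_k)\eta&=(\xi+\ell_k')y_k&&(1\le k\le m),\\
 (\ell_0+u_k)\eta&=(\xi+x_{n+k})y_0&&(1\le k\le m),\\
 \ell_0\eta&=(\xi+\ell)y_0.
\end{align*}
For $\xi=\eta=1$, they say that $y_k=\ell_k$, $u_k=\ell_k\ell_k'=x_0x_{n+k}$, and $x_0\ell=0$. They thus have a rational zero with $\xi=\eta=1$ and $x_0>0$ exactly when $f$ has a rational zero.

Take as base point $\xi=\eta=1$, with all other unknowns zero. The differential of each equation there has the form $\ell_k-y_k$ or $\ell_k+u_{k'}-y_k$. The left parts are positive at a common point, and so are the right parts. Put $j=n+2m+3$ and $d=n+3m+4$. Choose rational bases $g_2,\ldots,g_{j-1}$ of the forms in the $x_i,u_k$, and $g_j,\ldots,g_{d-1}$ of the forms in the $y_k$, in which these parts have positive coefficients. Set
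\[
 w_1=\xi,\quad w_i=g_i-\xi\ \ (1<i<j),\qquad
 w_i=g_i-\eta\ \ (j\le i<d),\quad w_d=\eta.
\]
The base point becomes $\wo=(1,-1,\ldots,-1,1)$. The equations are split forms with $B=I$, and their gradients are positive. Choose $\vp_I$ and $\vp_J$, with positive rational entries on $I$ and $J$, so that $\wo\cdot\vp_I>0$, $\wo\cdot\vp_J>0$, and the finitely many ratios excluded by \eqref{eq:gradient} are avoided. Then $\wo\cdot\vp=0$ determines $p_j>0$. Define $\vh$ by $\vw\cdot\vh=x_0$, and apply Theorem~\ref{thm:local} with $\delta=1$.

A rational solution has $\xi,\eta,x_0>0$. Dividing its left part by $\xi$ and its right part by $\eta$ gives a rational zero of $f$. Conversely, a rational zero of $f$ gives a zero $(\vx,\vu,\vy)$ of the equations with $\xi=\eta=1$ and $x_0>0$. For rational $s>0$, the tuple $(s\vx,s^2\vu,s\vy)$ is another, and it tends to the base point as $s\to0$. Multiply its right unknowns, including $\eta$, by the rational factor that makes $\vw\cdot\vp=0$. This factor tends to $1$, so $\wo$ is a limit of rational solutions.
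\end{proof}

\section{Proof of the Main Theorem}\label{sec:main-proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Appending zero coordinates does not affect stratifiability, so the first item reduces to $d=4$. Theorem~\ref{thm:cones} turns an instance into finitely many covering problems. Lemma~\ref{lem:algorithm} and Proposition~\ref{prop:closure} decide them.

For the other two items, let $C$ be the conic set of Lemma~\ref{lem:elliptic} or Lemma~\ref{lem:polynomial}, and output a semilinear presentation of $C\cap\N^d$. By Theorem~\ref{thm:cones}, this set is stratifiable exactly when $C$ has a cover.
\end{proof}

The corollary below uses the result of Bhargava and Burungale \cite[Corollary~1.2(1)]{BB} that every computably enumerable subset of $\Q$ is Diophantine over $\Q$.

\begin{corollary}\label{cor:undecidable}
Granting that result, there is a least $d_0$ such that stratifiability in dimension $d_0$ is undecidable, and $d_0\ge5$. If $d_0>5$, the congruent number problem is decidable. In all sufficiently large dimensions, stratifiability is $\Sigma_1$-complete.
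\end{corollary}
\begin{proof}
Take $f$ such that $f(k,x_1,\ldots,x_n)$ has a rational zero exactly when $k$ belongs to the halting set. The number of multiplications needed does not depend on $k$, so the third item of Theorem~\ref{thm:main} gives $\Sigma_1$-hardness in one dimension, and hence in all larger ones. The problem is in $\Sigma_1$ because equality of semilinear sets is decidable. The first two items give the assertions about $d_0$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
Context-freeness of a semilinear letter-bounded language is decidable over four letters. Over five letters it is at least as hard as testing an elliptic curve with full rational $2$-torsion for positive rank, and beyond that it encodes arbitrary polynomial equations with linear overhead.

The exact value of $d_0$ remains open. By Corollary~\ref{cor:undecidable}, finding it requires either a proof of undecidability in dimension five or a proof that the congruent number problem is decidable. Lemma~\ref{lem:algorithm} suggests a more accessible question: is dimension five decidable with an oracle for Mordell--Weil groups, or do more complicated varieties already occur there? We have also made no attempt to bound the complexity of the algorithm in dimensions three and four.

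\parhead{AI disclosure.}
This paper was produced by an AI system and has not been refereed.

\appendix
\section{Proofs for the passage to cones}\label{app:cones}
\begin{lemma}\label{lem:translate}
Let $\pos P$ be a stratified cone, let $\vc c,\vc r\in\Z^d$, and let $N\ge1$. If $T=(\vc c+\pos P)\cap(\vc r+N\Z^d)$ is contained in $\N^d$, then $T$ is stratifiable.
\end{lemma}
\begin{proof}
Scale $P$ to be integral. Let $T_0$ be the finite set of points of $T$ of the form $\vc c+\sum\lambda_{\vp}\vp$ with all $\lambda_{\vp}\in(0,N]$. Reducing coefficients modulo $N$ gives $T=T_0+(NP)^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
\emph{From a stratification to covers.}
Let $S=\bigcup_k(\vb_k+P_k^*)$ with each $P_k$ stratified, and fix $\vc c$ and a rational $\vv\in C_{\vc c}$. Infinitely many points $\vc c+n!\,\vv$ lie in one set $\vb_k+P_k^*$. Along a subsequence, each coefficient of their representations is constant or tends to infinity. Let $P\subseteq P_k$ collect the periods of the second kind, and view $P$ as a matrix. Absorbing the other periods into the base gives
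\[
 \vc c+n!\,\vv=\vb+P\vc\lambda_n,\qquad \vb+P^*\subseteq S,
\]
where all entries of the integer vector $\vc\lambda_n$ tend to infinity.

Subtracting two of these equations shows that $\vv\in\Span P$. Hence $n!\,\vv$ is an integer combination of $P$ for large $n$, and so $\vc c-\vb=P\vc\mu$ for an integer vector $\vc\mu$. Then $n!\,\vv=P(\vc\lambda_n-\vc\mu)$ shows that $\vv\in\pos P$. Moreover $\pos P\subseteq C_{\vc c}$: for rational $\vc\nu>0$ and large $n$,
\[
 \vc c+n!\,P\vc\nu=\vb+P(\vc\mu+n!\,\vc\nu)\in S.
\]
Only finitely many sets $P$ can occur, so we obtain a cover of $C_{\vc c}$.

\emph{From covers to a stratification.}
Let $\widehat\Z$ be the profinite completion of $\Z$, and fix $\vz\in\widehat\Z^d$. Choose $\vc c\in\Z^d$ with $\vc c\equiv\vz\pmod M$ such that $\va\cdot\vc c=\va\cdot\vz$ for every atom $\va\cdot\vx\ge b$ with $\va\cdot\vz\in\Z$. This is possible because an integer linear system that is solvable in $\widehat\Z$ is solvable in $\Z$, by the Smith normal form.

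For each atom, $\va\cdot(\vz-\vc c)$ is not a nonzero integer. So there is a multiple $N$ of $M$ such that every integer vector $\vx\equiv\vz\pmod N$ satisfies, for every atom,
\[
 \va\cdot(\vx-\vc c)=0\quad\text{or}\quad|\va\cdot(\vx-\vc c)|>|\va\cdot\vc c-b|.
\]
For such $\vx$, each atom has the same truth value at $\vx$ as its replacement has at $\vx-\vc c$. Thus $S$ and $\vc c+C_{\vc c}$ agree on this residue class. By Lemma~\ref{lem:translate}, the part of $S$ in the class is stratifiable. Since $\widehat\Z^d$ is compact, finitely many such classes exhaust $\Z^d$.

Finally, if $S=C\cap\N^d$ with $C$ conic, then $C_{\vc0}=C$. This gives one direction of the second assertion, and Lemma~\ref{lem:translate} gives the other.
\end{proof}

\section{Proofs for the upper bound}\label{app:upper}
\subsection{Testing one flag at a time}
For a generic flag and a rational form $g$, the sign of $g$ at $\vv_1+\epsilon\vv_2+\cdots$ for small $\epsilon$ is that of $g(\vv_i)$, where $V_i$ is the first subspace on which $g$ is nonzero. It is zero if there is no such subspace. The next proof is the usual compactness argument for such lexicographic sign conditions.

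\begin{proof}[Proof of Lemma~\ref{lem:compact}]
A flag that lies in a finite union of conic sets lies in one of them. This proves necessity.

Now suppose that $C$ has no cover. There are countably many stratified cones contained in $C$, so some sequence $\vx_n\in C$ eventually avoids each of them. Pass to a subsequence on which every rational form has an eventually constant sign. It suffices to find a generic flag giving each rational form this sign, since that flag lies in $C$ and in none of the cones.

We use induction on the dimension of a rational subspace $U$ containing the sequence, and find a frame inside $U$. If the sequence is eventually zero, take the empty flag. Otherwise, let $\vv_1$ be an accumulation point of $\vx_n/\|\vx_n\|$, and let $V_1$ be the least rational subspace containing $\vv_1$. Project the sequence along $V_1$ onto a rational complement of $V_1$ in $U$, and obtain $\vv_2,\ldots,\vv_k$ by induction. A rational form that is nonzero on $V_1$ is nonzero at $\vv_1$, and its sign there is the required one. A form that vanishes on $V_1$ is unaffected by the projection.
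\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:algorithm}]
Fix a frame. For $\vt$ in a parameter set $W$, let $\lambda_a$ be the coordinate forms of the basis $\vp_1,\ldots,\vp_r$ of its span. Call a flag \emph{served} if, for some shape, some $\iota$, and some $\vt\in W$ in the closure of $W\cap\Q^n$,
\begin{equation}\label{eq:served}
 \lambda_a(\vv_{\iota(a)})>0\qquad(1\le a\le r).
\end{equation}
By hypothesis, the served flags form a computable semialgebraic set.

The inequalities \eqref{eq:served} are open in $\vt\in W$, so they also hold at a rational point of $W$. By \eqref{eq:W}, $\lambda_a$ vanishes on $V_i$ for $i<\iota(a)$. A served flag therefore lies in a stratified cone contained in $C$. Conversely, suppose that a generic flag lies in such a cone, which we may take to have independent generators. Its span contains every $V_i$. Letting $\iota(a)$ be the first $i$ with $\lambda_a$ nonzero on $V_i$ shows that the flag is served.

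Decompose the set of unserved flags lying in $C$ into connected analytic cells. A nonzero rational form on $V_i$ vanishes either on a whole cell or on a nowhere dense part of it. By Baire's theorem, a cell contains a generic flag exactly when no such form vanishes on the whole cell, for any $i$. This can be decided: compute a basis of algebraic vectors for the real span of the projection of the cell to $V_i$, and solve a linear system over $\Q$.

Now search in parallel for a cover of $C$ and for a frame with an unserved generic flag lying in $C$. By Lemma~\ref{lem:compact}, exactly one search succeeds.
\end{proof}

\subsection{Contact polynomials}
From now on $d=4$. We will argue by induction on $n$, so we allow the fixed members of a shape to be arbitrary nonnegative rational vectors. Index the moving vectors by $1,\ldots,n$.

Write $\R_{\ge0}^4\setminus C$ as a finite union of sets $\pos A_s$, each $A_s$ being a finite set of nonnegative rational vectors. Let $\cA$ consist of $\ve_1,\ldots,\ve_4$, the fixed $\vp_a$, the members of all $A_s$, and rational bases of the $V_i$. A \emph{contact polynomial} is the determinant of four vectors, each of which is moving or in $\cA$. It has degree at most one in each $t_a$.

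The signs of the maximal minors of a spanning list of vectors determine the sign patterns of its linear dependencies \cite[Chapter~3]{OM}. Hence the signs of the contact polynomials determine membership in $W$.

Let $\cF$ be the set of irreducible factors, up to scalars, of the nonzero contact polynomials with at most three moving columns. Distinct factors of a multilinear polynomial have disjoint sets of variables, and it follows that they can be taken rational. Let $D$ be the set of $\vt\in(\mathbb C\setminus\{0\})^n$ at which the moving vectors are independent. For $\cF'\subseteq\cF$, let $Z(\cF')$ be the set of its common zeros in $D$. Write $\cF_\Gamma$ for the members of $\cF$ that vanish on a set or point $\Gamma$. We have:
\begin{equation}\label{eq:stability}
 \text{if }\vt\in W,\text{ then all real points of }Z(\cF_{\vt})\text{ close enough to }\vt\text{ are in }W.
\end{equation}

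Call a set \emph{thin} if it lies in finitely many hyperplanes of the form $t_a=c$. We need three observations.

\parhead{Solving for a variable.}
Suppose that $f\in\cF$ has two or three variables, one of which is $t_a$. Write $f=\alpha t_a+\beta$. The polynomials $\alpha,\beta$ are coprime and involve at most two variables, so they have finitely many common zeros in those variables. Outside a thin set, the zeros of $f$ therefore satisfy $\alpha\ne0$ and $t_a=-\beta/\alpha$.

\parhead{Factors with three variables.}
Such a factor is a whole determinant $f=\det(\vp_a,\vp_b,\vp_c,\vq)$. If $f$ has a zero in $D$, the three supports form a spanning tree on $\{1,2,3,4\}$. Indeed, two equal supports, say those of $\vp_a$ and $\vp_b$, would give a factor $t_a-t_b$. If the supports formed a triangle, $f$ would vanish only where the three vectors are dependent.

For a tree, the form $\vy$ that vanishes on $\vp_a,\vp_b,\vp_c$ and has $y_1=1$ has distinct Laurent monomials as its entries, up to sign. The polynomial $f$ is a monomial multiple of $\vy\cdot\vq$. In particular, $f$ determines $\vq$ up to a scalar.

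\parhead{Two factors within three variables.}
Let $\Gamma\subseteq D$ be irreducible and not thin, so that no coordinate is constant on it. Suppose that distinct $f,g\in\cF_\Gamma$ together involve at most three variables. We claim that they involve exactly three, say $t_a,t_b,t_c$, and that on $\Gamma$ these are rational functions of $t_a$ with coefficients in $\Q$.

Each of $f,g$ has at least two variables. They cannot have the same two, since $\Gamma$ would be thin. If $f$ involves only $t_a,t_b$, solve $f$ for $t_b$ and then $g$ for $t_c$.

Otherwise $f$ and $g$ are determinants whose last columns $\vq,\vq'$ are independent. On $\Gamma$, the hyperplane spanned by $\vp_a,\vp_b,\vp_c$ contains $\vq$ and $\vq'$. It is thus the kernel of a member $\pi=\pi_0+s\pi_1$ of a rational pencil, where $s\in\mathbb P^1$. Write $\vp_a=\ve_i+t_a\ve_{i'}$. The coefficient of $t_a$ in $f$ is $\det(\ve_{i'},\vp_b,\vp_c,\vq)$, which is nonzero outside a thin set. There $\pi(\ve_{i'})\ne0$, and $t_a=-\pi(\ve_i)/\pi(\ve_{i'})$ is a fractional linear function of $s$ over $\Q$. It is nonconstant, hence invertible. The same holds for $t_b$ and $t_c$, which proves the claim.

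\subsection{Classifying the components}
A \emph{component} is an irreducible component of some $Z(\cF')$. There are finitely many, and each component $\Gamma$ is an irreducible component of $Z(\cF_\Gamma)$.

\begin{lemma}\label{lem:components}
Every component $\Gamma$ is of one of the following types. A type, and the exceptional set that it mentions, can be computed.
\begin{enumerate}
\item $\Gamma$ is thin.
\item $\Gamma$ has no rational point.
\item Outside a thin set, every real point of $\Gamma$ is a limit of rational points of $\Gamma$.
\item $n=4$ and $\Gamma$ is a curve. After renumbering, $\cF_\Gamma$ consists of three polynomials $G(t_1,t_3)$, $F(t_1,t_2,t_4)$, and $F'(t_2,t_3,t_4)$, each involving all its listed variables. Their gradients are independent on $\Gamma$ outside a finite set.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume that $\Gamma$ is not thin. It has the third type if, outside a thin set, it is a graph of rational functions over $\Q$. The same holds if it is a curve birational to a line over $\Q$, because finite sets are thin. The first remark settles the case $|\cF_\Gamma|\le1$.

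Suppose that two members of $\cF_\Gamma$ together involve at most three variables. By the third observation, these variables describe a rational curve parametrized by $t_a$. If $n=3$, we are done. If $n=4$ and some member of $\cF_\Gamma$ involves the fourth variable, solve for that variable; then $\Gamma$ is a rational curve. If none does, $\Gamma$ is the part in $D$ of the product of the curve with a line. In each case $\Gamma$ has the third type, with finitely many exceptional values of $t_a$.

We may now assume that $n=4$ and that any two members of $\cF_\Gamma$ together involve all four variables. Take two members. Each has a variable that the other lacks. Solving for these two variables shows that, outside a thin set, the common zeros form a graph over the other two. If $\Gamma$ is a surface, it has the third type. Otherwise $\Gamma$ is a curve, and $|\cF_\Gamma|\ge3$. The sets of variables omitted by the members of $\cF_\Gamma$ are pairwise disjoint and have size one or two. This leaves two cases.

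\emph{Every member has three variables.}
At least three of the four triples of supports are spanning trees. The four supports thus form a connected graph with exactly one cycle, and each omitted edge is on that cycle. Renumber so that some member omits $\vp_4=\ve_i+t_4\ve_{i'}$. Let $\vy$ be the form that vanishes on $\vp_1,\vp_2,\vp_3$ and has $y_1=1$, and put $\tau=-t_4y_{i'}/y_i$. The change of variables from $\vt$ to $(y_2,y_3,y_4,\tau)$ is invertible and monomial, up to signs.

Let $\vp_a$ be another edge of the cycle. Deleting $\vp_a$ and $\vp_4$ splits the vertices into a part $B$ containing $i$ and a part $\bar B$ containing $i'$. The form $\tau\vy_B+\vy_{\bar B}$ vanishes on all moving vectors except possibly $\vp_a$. Every equation in $\cF_\Gamma$ therefore reads
\[
 \vy\cdot\vq=0\qquad\text{or}\qquad\tau\,\vy\cdot\vq_B+\vy\cdot\vq_{\bar B}=0,
\]
and is linear in $\vy$.

If $\tau$ is an irrational constant on $\Gamma$, then $\Gamma$ has the second type. If $\tau$ is a rational constant, then in the new variables $\Gamma$ is the part in $D$ of a rational affine subspace, and it has the third type. Suppose that $\tau$ is nonconstant. The linear system over $\Q(\tau)$ is consistent, since it has a solution in the function field of $\Gamma$. Its solution is unique, because otherwise $\Gamma$ would lie in a larger irreducible subset of $Z(\cF_\Gamma)$. So $\Gamma$ is birational over $\Q$ to the $\tau$-line.

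\emph{One member has two variables.}
Then $\cF_\Gamma=\{G,F,F'\}$ as in the fourth type. Solve $G$ for $t_3$ and $F$ for $t_4$, substitute in $F'$, and clear the denominator. The result is a polynomial $\Phi\in\Q(t_1)[t_2]$ of degree at most two. It is nonzero, since $\Gamma$ is a one-dimensional component. In the function field of $\Gamma$, the element $t_2$ is a root of $\Phi$. If it is a double root, then $t_2\in\Q(t_1)$ and $\Gamma$ is a rational curve. Otherwise $\partial\Phi/\partial t_2$ has finitely many zeros on $\Gamma$, and $\Gamma$ has the fourth type.

All the case distinctions are decidable, and all the exceptional sets are given by explicit polynomial equations.
\end{proof}

\subsection{Withdrawing a face}
We have no parametrization for components of the fourth type. Instead we approximate their points by rational points of $W$ off the curve.

\begin{lemma}\label{lem:withdraw}
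Let $\vt\in W$ and $\cF_{\vt}=\{G,F,F'\}$, with variables as in the fourth type. Suppose that the three gradients are independent at $\vt$, and that each polynomial has a nonzero derivative at $\vt$ in each of its variables. Then $\vt$ is a limit of rational points of $W$.
\end{lemma}
\begin{proof}
Here $r=n=4$, so $\vp_1,\ldots,\vp_4$ is a basis of $\R^4$. Let $\lambda_1,\ldots,\lambda_4$ be its coordinate forms, which depend on the parameters. Exchanging the indices $1$ and $3$ exchanges the roles of $F$ and $F'$, so we may assume that $\iota(1)\le\iota(3)$.

Up to a scalar, $F'=\det(\vp_2,\vp_3,\vp_4,\vq')$. If some member of $\bigcup_sA_s$ is proportional to $\vq'$, take it as $\vq'$. Any other such member is then a positive multiple of $\vq'$, since both are nonnegative.

Near $\vt$, the surface $G=F=0$ is a graph of rational functions of $t_1,t_2$ over $\Q$. On it, $F'$ has a nonzero differential at $\vt$. Hence the surface has rational points $\vt'$, arbitrarily close to $\vt$, at which $\lambda_1(\vq')<0$. We show that they belong to $W$.

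Call a contact polynomial \emph{critical} if its columns are $\vp_2,\vp_3,\vp_4$ and a nonzero multiple of $\vq'$. Every other contact polynomial has the same sign at $\vt'$ as at $\vt$. Indeed, if it vanishes at $\vt$, it is either zero or divisible by $G$ or $F$.

\emph{The inclusions of the $V_i$.}
These say that $\lambda_a(\vq)=0$ whenever $\vq$ is a basis vector of $V_i$ and $i<\iota(a)$. Each equation is the vanishing of a contact polynomial, so it persists unless that polynomial is critical. In the critical case $a=1$ and $\vq$ is proportional to $\vq'$. Since $i<\iota(1)\le\iota(3)$, we also have $\lambda_3(\vq')=0$ at $\vt$. So $\vq'\in\Span\{\vp_2,\vp_4\}$ at $\vt$, and the four contact polynomials $\det(\vp_2,\vp_4,\vq',\ve_l)$ vanish there. They involve neither $t_1$ nor $t_3$, so none of $G,F,F'$ divides them unless they are zero. They are therefore identically zero. This gives $F'=0$, a contradiction.

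\emph{The inclusion in $C$.}
Fix $s$. At $\vt$, the open cone $\pos\{\vp_1,\ldots,\vp_4\}$ is disjoint from $\pos A_s$. So some nonzero form $g$ is nonnegative on the $\vp_a$ and nonpositive on $A_s$. Conversely, such a form at $\vt'$ proves disjointness there.

The forms satisfying these inequalities make up a pointed polyhedral cone; take $g$ on an extreme ray. Then $g$ vanishes on three independent vectors among the $\vp_a$ and $A_s$. Up to a scalar, it is the determinant with these three columns. Define a form at $\vt'$ by the same formula. The required inequalities are sign conditions on contact polynomials, so they persist if none of those polynomials is critical.

If one is critical, then $g$ vanishes on $\vp_2,\vp_3,\vp_4$ at $\vt$, and is a positive multiple of $\lambda_1$. In this case use $\lambda_1$ at $\vt'$. It is negative on the positive multiples of $\vq'$, by the choice of $\vt'$. On the other members of $A_s$ it has the same sign as at $\vt$.
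\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:closure}]
The case $n=0$ is immediate. For $n>0$, compute a finite union $T$ of hyperplanes $t_a=c$, with $c$ algebraic, that contains the thin components, the exceptional sets of Lemma~\ref{lem:components}, and the thin sets of the first observation. Obtain a semialgebraic set $W^\circ$ by removing from $W$ both $T$ and the components of the second type.

Let $\vt\in W^\circ$, and let $\Gamma$ be an irreducible component of $Z(\cF_{\vt})$ through $\vt$. Then $\cF_\Gamma=\cF_{\vt}$, and $\Gamma$ has the third or fourth type. By \eqref{eq:stability} or Lemma~\ref{lem:withdraw}, respectively, $\vt$ is a limit of rational points of $W$.

Every rational point of $W$ outside $W^\circ$ lies in one of the hyperplanes $t_a=c$ of $T$ with $c$ rational and positive. The section of $W$ by such a hyperplane is a parameter set with one fewer moving vector. The desired closure is thus the union of the closure of $W^\circ$ and finitely many sets given by the induction hypothesis.
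\end{proof}

\section{Proofs for the lower bound}\label{app:lower}
We keep the notation of Section~\ref{sec:lower} and scale $\vp$ so that $p_1=1$. Points, lines, and balls are taken in the affine \emph{chart} $x_1=1$.

\subsection{The cones through the designated point}
For $\vw\in\cW$, put
\[
 \sigma(\vw)=\{\vx>0:\vw\cdot\vx=0,\ \vw\cdot\vx_I>0,\ \vw\cdot\vx_J>0\}.
\]
This set contains $\vp$ and spans $\vw^\perp$. Solving for the coefficients shows that it is the set of positive combinations of the vectors
\begin{equation}\label{eq:generators}
 |w_i|\ve_1+w_1\ve_i\quad(1<i\le j),\qquad
 w_d\ve_i+|w_i|\ve_d\quad(j\le i<d).
\end{equation}
Their supports do not cross, so $\sigma(\vw)$ is a stratified cone when $\vw$ is rational.

\begin{lemma}\label{lem:unique}
If $\vw\in\cW$ and a stratified cone satisfies $\vp\in\pos P\subseteq\vw^\perp$, then $\pos P=\sigma(\vw)$.
\end{lemma}
\begin{proof}
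By the signs of $\vw$, each member of $P$ has support $\{1,i\}$ or $\{i,d\}$ with $1<i<d$. Its support determines it up to a positive scalar. Since $\vw\cdot\vp_I>0$, some support $\{1,i\}$ has $i\ge j$. Since $\vw\cdot\vp_J>0$, some support $\{i',d\}$ has $i'\le j$. These two do not cross, so $i=i'=j$. All other supports must then occur in \eqref{eq:generators}. All of those are needed, because $\vp>0$.
\end{proof}

\subsection{Covering the complement of small obstacles}
Let $g$ be a rational form in $x_2,\ldots,x_d$, and let $\alpha<\beta$ be rational or infinite. The \emph{slab}
\[
 \{\vx>0:\alpha x_1<g(\vx)<\beta x_1\}
\]
has a cover. To see this, clear denominators. For finite $\alpha,\beta$, a positive integer vector $\vc n$ is in the slab exactly when $g(\vc n)$ is a sum of $n_1$ integers from $[\alpha,\beta]$, not all equal to $\alpha$ and not all equal to $\beta$. An automaton with one signed counter can guess and check such a sum. It can also check a single homogeneous inequality, which handles infinite endpoints. Theorems~\ref{thm:GS} and~\ref{thm:cones} then give a cover.

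Let $\vz_0,\ldots,\vz_m$ be distinct positive algebraic points of the chart. For each $i$, let $G_i$ be a basis of the rational forms in $x_2,\ldots,x_d$ such that
\begin{equation}\label{eq:separating}
 g(\vz_i)\ne g(\vz_l)\qquad(g\in G_i,\ l\ne i).
\end{equation}
A \emph{$G_i$-box} is a subset of the chart defined by inequalities $\alpha_g\le g(\vx)\le\beta_g$ for $g\in G_i$, with rational $\alpha_g\le\beta_g$. For a subset $O$ of the chart, put $C(O)=\{\vx>0:\vx/x_1\notin O\}$.

\begin{lemma}\label{lem:background}
One can compute $\epsilon>0$ such that, whenever each $O_i$ is a $G_i$-box within distance $\epsilon$ of $\vz_i$, the set $C(\bigcup_iO_i)$ has a cover.
\end{lemma}
\begin{proof}
Put $O=\bigcup_iO_i$. Choose a set $G_*$ of $(m+1)(d-2)+1$ rational forms in $x_2,\ldots,x_d$, any $d-1$ of which are independent. Let $G$ be the union of $G_*$ and the $G_i$. For $g\in G$, the condition $g(\vx)\notin g(O)$ defines finitely many slabs disjoint from $O$. It suffices to show that a point $\vx$ of the chart with $g(\vx)\in g(O)$ for all $g\in G$ belongs to $O$.

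By the pigeonhole principle, there is an $i$ such that $g(\vx)\in g(O_i)$ for $d-1$ members of $G_*$. Hence $\|\vx-\vz_i\|\le\kappa\epsilon$, for a computable $\kappa$ that depends only on $G_*$. For small $\epsilon$, \eqref{eq:separating} now excludes $g(\vx)\in g(O_l)$ for $g\in G_i$ and $l\ne i$. So $g(\vx)\in g(O_i)$ for all $g\in G_i$, and $\vx\in O_i$.
\end{proof}

The lemma applies to segments. Suppose that a line through $\vz_i$ has a rational direction and contains no other $\vz_l$. Then $G_i$ can be chosen so that $d-2$ of its members vanish on this direction. Every segment with rational endpoints and this direction is then a $G_i$-box.

\subsection{Two segments for each equation}
Let $Q$ be one of the split forms, written as in \eqref{eq:split}, and let $\vz=\nabla Q(\wo)$. Then
\[
 \vz_B=(\wo\cdot\vb)\va+(\wo\cdot\vb')\va',\qquad
 \vz_{\bar B}=(\wo\cdot\va)\vb+(\wo\cdot\va')\vb'.
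\]
Both parts are nonzero and orthogonal to $\wo$. The vectors $\va,\va'$ are independent, as are $\vb,\vb'$. Otherwise $Q$ would be a product of two linear forms, one on each block, and one part of $\vz$ would vanish. Since $Q(\wo)=0$, there is a real $\kappa\ne0$ with
\[
 (\wo\cdot\va,\ \wo\cdot\va')=\kappa\,(\wo\cdot\vb',\ -\wo\cdot\vb).
\]
Let $\alpha$ be a rational number such that $\beta=-\alpha\kappa$ is positive and different from $1$. Put
\[
 \vg_1=\alpha\va+\vb',\qquad \vg_2=\alpha\va'-\vb,\qquad
 \vx(\vw)=(\vw\cdot\vg_1)\vg_2-(\vw\cdot\vg_2)\vg_1.
\]
When nonzero, $\vx(\vw)$ spans the intersection of $\vw^\perp$ with the plane $\Pi_\alpha=\Span\{\vg_1,\vg_2\}$. Direct substitution gives
\begin{equation}\label{eq:crossing}
 \vw\cdot\vx(\vw)_B=\alpha Q(\vw),\qquad
 \vx(\wo)=\frac{\beta-1}{\kappa}\,(\beta\vz_B+\vz_{\bar B}).
\end{equation}
The \emph{test line} is the trace of $\Pi_\alpha$ on the chart. Its \emph{center} is the point proportional to $\beta\vz_B+\vz_{\bar B}$. A \emph{test segment} is a segment of this line that has positive rational endpoints and contains the center in its relative interior.

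\begin{lemma}\label{lem:test}
For all $\vw\in\cW$ close enough to $\wo$, the cone $\sigma(\vw)$ meets a given test segment if and only if $(1-\beta)Q(\vw)>0$.
\end{lemma}
\begin{proof}
The hyperplane $\vw^\perp$ meets the segment in the single point $\widehat{\vx}=\vx(\vw)/x(\vw)_1$, which is near the center. Let $B'$ be the member of $\{I,J\}$ other than $B$. We have $\wo\cdot\vz_{B'}=-w_j^\circ z_j>0$, so $\vw\cdot\widehat{\vx}_{B'}>0$. Thus $\widehat{\vx}\in\sigma(\vw)$ exactly when $\vw\cdot\widehat{\vx}_B>0$. By \eqref{eq:crossing}, this number has the sign of $\alpha\kappa(\beta-1)Q(\vw)=\beta(1-\beta)Q(\vw)$.
\end{proof}

One test segment with $\beta<1$ and one with $\beta>1$ therefore impose $Q(\vw)=0$.

We can choose two such test lines for each $Q_k$ so that no line contains $\vp$ or the center of another. Indeed, for a fixed form, the planes $\Pi_\alpha$ meet pairwise only in $\vc0$. So a given point lies on at most one of its test lines. Also, a given test plane contains at most one center of any given form. Otherwise it would contain the part $\vz_B$ of that form's gradient, whereas a test plane has no nonzero vector supported in $I$ or in $J$. Each successive choice of $\alpha$ thus has to avoid only finitely many values.

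\subsection{Proof of the local reduction}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $H'$ and $H''$ be the spaces of forms that vanish at $\vp$ and are supported in $\{1,\ldots,j\}$ and $\{j,\ldots,d\}$, respectively. Then $\vp^\perp=H'\oplus H''$. Write $\wo=\vw'+\vw''$ accordingly. The form $\vw'$ is positive in position $1$ and negative in positions $2,\ldots,j$. The form $\vw''$ is positive in position $d$ and negative in positions $j,\ldots,d-1$.

We make five successive choices. Each is a choice of rational or algebraic numbers subject to a first-order condition over the reals, so it can be made by search.

\emph{1. Centers.}
Choose the test lines as above. Let $Y$ be the set of positive points of the chart at which $\vw'$ and $\vw''$ vanish. It contains $\vp$ and has dimension $d-3\ge2$. On $Y$ we have $\wo\cdot\vx_I>0$ and $\wo\cdot\vx_J>0$. The ratios $x_1/x_2$ and $x_{d-1}/x_d$ are nonconstant on $Y$, and neither $\ve_2$ nor $\ve_{d-1}$ is parallel to $Y$.

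Choose two more centers $\vy',\vy''\in Y$, with associated lines $\vy'+\R\ve_2$ and $\vy''+\R\ve_{d-1}$, and count $\vp$ as a center without a line. For a general choice, the centers are distinct and none is on the line of another. By \eqref{eq:gradient}, we can also ensure that every other center differs from $\vp$ in both ratios $x_1/x_2$ and $x_{d-1}/x_d$.

\emph{2. Size of the obstacles.}
Choose bases satisfying \eqref{eq:separating} and adapted to these lines, and take $\epsilon$ from Lemma~\ref{lem:background}. Decrease $\epsilon$ until the closed $\epsilon$-balls around the centers satisfy the following conditions.
\begin{itemize}
\item They are pairwise disjoint and consist of positive points.
\item For each of the two ratios, its range on the ball around $\vp$ is disjoint from its range on every other ball.
\item On the balls around $\vy'$ and $\vy''$, we have $\wo\cdot\vx_I>0$ and $\wo\cdot\vx_J>0$.
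\end{itemize}
Inside the respective balls, fix the test segments and a box $O_0$ with $\vp$ in its interior. By Lemma~\ref{lem:test}, there is $\eta\in(0,\delta)$ with the following property. For $\vw\in\cW$ with $\|\vw-\wo\|<\eta$, the cone $\sigma(\vw)$ misses all the test segments exactly when all $Q_k(\vw)$ vanish.

\emph{3. Two confining segments.}
Choose a rational $\rho\in(0,1)$ such that $\|\vw'+s\vw''-\wo\|<\eta$ for all $s\in[\rho,1/\rho]$. In the ball around $\vy'$, choose rational points $\vq_1,\vq_2$ that differ by a multiple of $\ve_2$ and satisfy
\begin{equation}\label{eq:confine}
 \vw'\cdot\vq_1<0,\quad \vw''\cdot\vq_1<0,\quad \vw''\cdot\vq_2<0,\quad
 (\vw'+\rho\vw'')\cdot\vq_2>0>(\vw'+\vw'')\cdot\vq_2.
\end{equation}
To find them, start at a rational point very near $\vy'$ where $\vw''$ is negative, and move along $\ve_2$. This changes the value of $\vw'$ but not that of $\vw''$. The first \emph{confining segment} is $[\vq_1,\vq_2]$. Choose the second near $\vy''$, with direction $\ve_{d-1}$ and the roles of $\vw',\vw''$ exchanged.

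\emph{4. The obstacle at $\vp$.}
Choose rational polytopes $\Delta_0'\subseteq H'$ and $\Delta''\subseteq H''$ that are neighborhoods of $\vw'$ and $\vw''$. Take them so small that all $\vu'\in\Delta_0'$ and $\vu''\in\Delta''$ satisfy the following conditions.
\begin{itemize}
\item They have the sign patterns of $\vw',\vw''$. In particular, $\vu'+s\vu''\in\cW$ for all $s>0$.
\item We have $\|\vu'+s\vu''-\wo\|<\eta$ for $s\in[\rho,1/\rho]$.
\item The inequalities \eqref{eq:confine}, and those for the second confining segment, hold with $\vu',\vu''$ in place of $\vw',\vw''$.
\item On both confining segments, $\vu'\cdot\vx_I>0$ and $\vu''\cdot\vx_J>0$.
\end{itemize}
It follows that $\sigma(\vu'+s\vu'')$ meets the first confining segment if $0<s\le\rho$, meets the second if $s\ge1/\rho$, and meets neither if $s=1$.

Put $\Delta'=\{\vu\in\Delta_0':\vu\cdot\vh\ge0\}$. It has nonempty interior in $H'$, because $\vw'\cdot\vh=\wo\cdot\vh\ge0$ and $\vh$ is not orthogonal to $H'$. Define
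\[
 K=\{\vx\in\R^d:\vu\cdot\vx\ge0\text{ for all }\vu\in\Delta'\cup\Delta''\}.
\]
Its dual cone $K^*$ is generated by $\Delta'\cup\Delta''$ and has full dimension in $\vp^\perp$. So $K$ is a pointed cone modulo $\R\vp$. The relative interior of $K^*$ consists of the forms in $\vp^\perp$ that are positive on $K\setminus\R\vp$.

\emph{5. The output.}
Let $\Sigma$ be the union of the test and confining segments. Output the conic set
\[
 C=C\bigl(\Sigma\cup(O_0\cap K)\bigr)\ \cup\ \R_{>0}\,\vp.
\]

\emph{The points off the ray of $\vp$ are always covered.}
Lemma~\ref{lem:background} gives a cover of $C(\Sigma\cup O_0)$. It remains to cover the rays through $O_0\setminus K$. At a point of this set, some vertex $\vu$ of $\Delta'$ or $\Delta''$ is negative. Suppose that $\vu\in\Delta'$; the other case is symmetric and uses the ratio $x_1/x_2$.

Choose a rational open interval $(\alpha,\beta)$ that contains the range of $x_{d-1}/x_d$ on $O_0$ and misses its range on $\Sigma$. The set
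\[
 \{\vx>0:\vu\cdot\vx<0,\ \alpha x_d<x_{d-1}<\beta x_d\}
\]
contains our point and avoids both $K$ and $\Sigma$. Since $\vu$ is supported in $\{1,\ldots,d-2\}$, the language of its integer points is a concatenation of two one-counter languages. By Theorems~\ref{thm:GS} and~\ref{thm:cones}, the set has a cover. Hence $C\setminus\R_{>0}\,\vp$ has a cover.

\emph{A cover yields a solution.}
Let $\sigma\subseteq C$ be a stratified cone containing $\vp$. Its span meets $K$ only in $\R\vp$. Indeed, for any other $\vx$ in the intersection and small $\theta>0$, the point $\vp+\theta\vx$ would lie both in $\sigma$ and on a deleted ray through $O_0\cap K$.

By separation in $\R^d/\R\vp$, some $\vw$ in the relative interior of $K^*$ vanishes on $\sigma$. After scaling, $\vw=\vu'+s\vu''$ with $\vu'\in\Delta'$, $\vu''\in\Delta''$, and $s>0$. Being in the relative interior, it satisfies $\vw\cdot\vh>0$. Lemma~\ref{lem:unique} gives $\sigma=\sigma(\vw)$. So $\vw^\perp$ is a rational subspace, and $\vw$ is proportional to a rational vector.

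Since $\sigma$ misses the confining segments, $\rho<s<1/\rho$, and thus $\|\vw-\wo\|<\eta$. Since $\sigma$ misses the test segments, every $Q_k(\vw)$ vanishes. A slight rescaling of $\vw$ is a rational solution within distance $\delta$ of $\wo$.

\emph{A nearby solution yields a cover.}
Let $\vw=\vu'+\vu''$ be a rational solution close to $\wo$, with $\vu'\in H'$ and $\vu''\in H''$. As $\vu'\cdot\vh=\vw\cdot\vh>0$, the two summands are interior points of $\Delta'$ and $\Delta''$. Hence $\vw^\perp\cap K=\R\vp$. The cone $\sigma(\vw)$ misses the confining segments because $s=1$, and it misses the test segments because $\vw$ is a solution. It is therefore a stratified cone with $\vp\in\sigma(\vw)\subseteq C$. Adding it to the cover of $C\setminus\R_{>0}\,\vp$ gives a cover of $C$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPR} S.~Basu, R.~Pollack, and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.
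\bibitem{BB} M.~Bhargava and A.~Burungale. A Diophantine definition of $\Z$ in $\Q$. arXiv:2611.16130, 2026.
\bibitem{OM} A.~Bj\"orner, M.~Las Vergnas, B.~Sturmfels, N.~White, and G.~M. Ziegler. \emph{Oriented Matroids}. Cambridge University Press, second edition, 1999.
\bibitem{Cad} M.~Cadilhac. Rational polynomial solvability reduces to stratifiability of semilinear sets. arXiv:2610.27482, 2026.
\bibitem{CKMSW} D.~Chistikov, S.~Kiefer, I.~Maru\v{s}i\'c, M.~Shirmohammadi, and J.~Worrell. On restricted nonnegative matrix factorization. arXiv:1605.07061, 2016.
\bibitem{DDM} S.~Das, D.~De, and S.~Mondal. $2$-Selmer groups, $2$-class groups, and congruent numbers. arXiv:2604.23482, 2026.
\bibitem{DHM} M.~G. Dobbins, A.~Holmsen, and T.~Miltzow. A universality theorem for nested polytopes. arXiv:1908.02213, 2019.
\bibitem{GS66} S.~Ginsburg and E.~H. Spanier. Semigroups, Presburger formulas, and languages. \emph{Pacific Journal of Mathematics}, 16(2):285--296, 1966.
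\bibitem{IS} O.~H. Ibarra and S.~Seki. On the open problem of Ginsburg concerning semilinear sets and related problems. \emph{Theoretical Computer Science}, 501:11--19, 2013.
\bibitem{LPS} J.~Leroux, V.~Penelle, and G.~Sutre. The context-freeness problem is coNP-complete for flat counter systems. In \emph{ATVA 2014}. Springer, 2014.
\bibitem{H10} OpenAI. Hilbert's tenth problem over the rational numbers. Preprint, \url{https://github.com/openai/math}, 2026.
\bibitem{ST} J.~H. Silverman and J.~Tate. \emph{Rational Points on Elliptic Curves}. Springer, 1992.
\bibitem{Sun} Z.-W. Sun. $\Z$ is diophantine over $\Q$ with 26 unknowns. arXiv:2611.14605, 2026.
\end{thebibliography}
\end{document}
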